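\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[paper=a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mh}{\mathcal{M}_{\mathrm{hyp}}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}

\title{The proportion of hyperbolic rational maps of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a rational map of degree $d$ drawn from the Fubini--Study volume. We prove that, as $d\to\infty$, it is hyperbolic with probability asymptotic to $8\area(\Mh)/(\pi d)$, where $\Mh$ is the union of the hyperbolic components of the Mandelbrot set. Moreover, a typical hyperbolic map has a single attracting cycle, whose period and multiplier are asymptotically distributed like those of a quadratic polynomial chosen uniformly in $\Mh$.
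\end{abstract}

\maketitle

\section{Introduction}

A rational map of the Riemann sphere is \emph{hyperbolic} if all of its critical orbits converge to attracting cycles. These are the maps whose dynamics is best understood. They form an open subset of the space $\mathrm{Rat}_d$ of maps of degree $d$, and a conjecture going back to Fatou predicts that this subset is dense.

In terms of measure, the situation is different. Rees \cite{Rees} showed that non-hyperbolic maps occupy positive volume in every degree $d\geq2$. This leaves open what proportion of $\mathrm{Rat}_d$ is hyperbolic, and what the maps making up this proportion look like.

We answer both questions in large degree. The space $\mathrm{Rat}_d$ is a Zariski open subset of $\C\mathrm{P}^{2d+1}$, and we give it the normalised Fubini--Study volume that is invariant under rotations of the source and of the target. In other words, our random map is $f=P/Q$, for independent Kostlan polynomials $P$ and $Q$.

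\subsection{Main result}
Let $\M$ be the Mandelbrot set, and let $\Mh\subset\M$ be the set of $\lambda$ for which $w^2+\lambda$ has an attracting cycle in $\C$. We call a map \emph{Collet--Eckmann} if the derivative grows exponentially along the orbit of every critical value. The Julia set of such a map is the whole sphere \cite{GS}.

\begin{theorem}\label{main}
Let $f$ be a random rational map of degree $d$. As $d\to\infty$:
\begin{enumerate}
\item[(i)] $\displaystyle d\cdot\PP[f\text{ is hyperbolic}]\longrightarrow\frac8\pi\area(\Mh)$.
\item[(ii)] Conditionally on being hyperbolic, $f$ has exactly one attracting cycle with probability tending to $1$. The period and multiplier of this cycle converge jointly in distribution to those of the attracting cycle of $w^2+\lambda$, for $\lambda$ uniform in $\Mh$.
\item[(iii)] $\displaystyle\limsup\ d\cdot\PP[f\text{ is not Collet--Eckmann}]\leq\frac8\pi\area(\M)$.
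\end{enumerate}
\end{theorem}

For instance, the components of periods one and two have areas $3\pi/8$ and $\pi/16$. Hyperbolic maps with an attracting cycle of these periods therefore have probabilities asymptotic to $3/d$ and $1/(2d)$. Numerical estimates of the area put the constant in (i) near $3.84$. It is conjectured that $\M\setminus\Mh$ has zero area, but we don't assume this.

\subsection{Structure and ideas of the proof}
Near a simple critical point $c$, the map can be rescaled to $w\mapsto\lambda(c)+w^2+\cdots$. Usually $\lambda(c)$ is huge. With probability of order $1/d$, some critical point has $\lambda(c)$ bounded, and this parameter is then asymptotically uniform. The work lies in showing that all other ways of producing an attracting cycle, of any period, have total probability $o(1/d)$.

The first step concerns short orbit segments. We reveal a critical orbit one point at a time. Each new point is nearly uniform, unless the orbit has just come close to its own past. Counting these collisions shows that, outside an event of probability $o(1/d)$, every critical orbit with $\lambda(c)$ away from $\M$ quickly gains a derivative equal to a large power of $d$ (Proposition \ref{goodprop}).

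The second step passes to infinite time. We perturb $f$ in a random direction, which doesn't change its law, and exclude parameters. For most perturbations, each of these critical orbits keeps expanding until it falls into the basin of the small quadratic map, if there is one. When there is one, it almost surely does fall in (Proposition \ref{core}).

\subsection{Organisation}
Section \ref{model} sets up the model. Sections \ref{step1} and \ref{step2} contain the two steps, and the proof of Theorem \ref{main} closes Section \ref{step2}.

\subsection{Notes and references}
Aspenberg strengthened the theorem of Rees by showing that Collet--Eckmann maps have positive measure \cite{Asp1}, and that slowly recurrent ones with simple critical points are density points \cite{Asp2}. Aspenberg, Bylund and Cui \cite{ABC} proved that their counterparts with non-empty Fatou set are density points of hyperbolic maps. These are local results in fixed degree, and they give no estimate of the total volumes. Small copies of $\M$ in parameter spaces go back to Douady--Hubbard \cite{DH}, and we use a quantitative version due to McMullen \cite{McM}.

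Parameter exclusion originates with Jakobson \cite{Jak} and Benedicks--Carleson \cite{BC}, from whom we take bound periods. Our treatment of deep returns follows ideas of Tsujii \cite{Tsu} and Gao--Shen \cite{GaoShen}. Pullbacks of controlled degree are used as in Ma\~n\'e's theorem \cite{Mane}, and the final density argument is close to that of \cite{ABC}. The count of collisions is an analogue of tangle-freeness for random regular graphs \cite{Bor}.

\section{Random rational maps: The probabilistic model}\label{model}

Distances, balls $\B(x,r)$ and norms of derivatives refer to the metric $|dz|/(1+|z|^2)$, which has total area $\pi$. We write $u(x)$ for the distance from $x$ to the critical set, and put
\[L=\log d,\qquad\delta=d^{-0.55},\qquad\theta(x,y)=\min\{1,\sqrt d\,\dist(x,y)\}.\]
The degree is always assumed to be large. The notation $X\lesssim Y$ means $X\leq d^{o(1)}Y$, while $X\preceq Y$ means $X\leq d^CY$ for an absolute constant $C$.

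The polynomials $\binom dj^{1/2}z^j$ are an orthonormal basis for an $\mathrm{SU}(2)$-invariant inner product. Let $F=(P,Q)$ have independent standard complex Gaussian coefficients $p_j,q_j$ in this basis, and let $f=P/Q$. Values and derivatives of $F$ at a point $x$ are read in a \emph{centred chart}, obtained by rotating $x$ to $0$. In such a chart we set $\zeta=\sqrt d\,z$. With $W=P'Q-PQ'$ and $\omega=|W|/\sqrt d$, we have
\[|f'(x)|=\sqrt d\,\omega(x)/\|F(x)\|^2.\]
If $\sup\|F\|\leq L$, then $P,Q$ and their $\zeta$-derivatives of bounded order are $O(L)$ for bounded $\zeta$. In particular, $\omega\lesssim\|F\|\lesssim1$.

\subsection{Conditioning}
\begin{lemma}\label{gauss}
Let $y_1,\dots,y_K$ be points, with $K\leq5\sqrt L$, each listed at most twice. Condition on the values of $F$ at these points, and on $F'$ at the repeated ones. For any point $x$ and unit linear form $\alpha$ on $\C^2$, the Gaussian variable $\alpha(F(x))$ has standard deviation $\gtrsim\prod_i\theta(x,y_i)$. The same holds for $\alpha(F'(x))/\sqrt d$ after conditioning also on $F(x)$.
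\end{lemma}
\begin{proof}
In a chart centred at $x$, let $h=\prod_i\theta(x,y_i)(1-\zeta/\zeta(y_i))$. Both $h$ and $\zeta h$ vanish at the $y_i$ to the required order. Since $\|\zeta^j\|^2\leq j^j$, their norms are at most $(CK)^{K+1}=d^{o(1)}$. The components of $\alpha(F)$ along these two polynomials give the two bounds.
\end{proof}

The lemma also applies when each point is chosen as a function of the information already revealed. We use it together with the following facts. A complex Gaussian $X$ with any mean and standard deviation $\sigma$ satisfies $\PP[|X|\leq r]\leq r^2/\sigma^2$ and $\E[\sigma/|X|]\leq2$. Also, if $\alpha$ vanishes on the line $y\in\C\mathrm P^1$, then $|\alpha(F(x))|\leq\|F(x)\|\dist(f(x),y)$.

\subsection{Tame maps}
\begin{defi}
We call $F$ \emph{tame} if:
\begin{itemize}
\item[(T1)] $d^{-2}\leq\|F\|\leq L$ everywhere;
\item[(T2)] $|W|+|W'|\geq d^{-10}$ everywhere;
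\item[(T3)] every component of the preimage of a ball of radius $2\delta$ is simply connected, has diameter at most $d^{-0.56}$, and is mapped with degree at most $10$.
\end{itemize}
\end{defi}

\begin{lemma}\label{tame}
$F$ is tame with probability $1-O(d^{-1.1})$.
\end{lemma}
\begin{proof}
By Gaussian tails on a net, $\sup\|F\|>L$ has probability smaller than any power of $d$. At a given point, $\|F\|\leq2d^{-2}$ has probability $O(d^{-8})$, so a $d^{-3}$-net gives (T1). After rotating the target so that $p_0=0$, we have
\begin{equation}\label{wr}
W(0)=\sqrt d\,p_1q_0,\qquad W'(0)=2\tbinom d2^{1/2}p_2q_0.
\end{equation}
Given $|q_0|\geq d^{-2}$, both are at most $2d^{-10}$ with probability $O(d^{-32})$. A $d^{-13}$-net gives (T2).

For (T3), we use the following observation. Let $\rho=O(d^{-0.06})$ and $\epsilon\geq\delta\rho$. Suppose that $|P|\lesssim\epsilon$ on an arc in $\{|\zeta|\leq2\rho\}$ of $\zeta$-diameter comparable to $\rho$. Then
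\begin{equation}\label{arc}
|p_j|\lesssim\epsilon\rho^{-j}\qquad(j\leq10).
\end{equation}
Indeed, the Taylor remainder is $\lesssim\rho^{11}\leq\epsilon$, and we can interpolate at eleven well-separated points of the arc.

Rotate the target so that the ball is centred within $\delta$ of $0$. It suffices to consider $O(\delta^{-2})$ rotations. If the bound on the diameter fails, then \eqref{arc} applies with $\rho=d^{-0.06}$ and $\epsilon=\delta$, in one of $O(d^{1.12})$ fixed charts. The same is true if the bound on the degree fails, because eleven zeros in such a disc make a function $\lesssim\rho^{11}$ there. These events have total probability
\[\lesssim d^{2.22}\prod_{j=0}^9(\delta\rho^{-j})^2\leq d^{-3}.\]

If a small component is not simply connected, then by the maximum principle it contains a curve surrounding a preimage of the antipode of the centre of the ball. Let $\rho$ be its $\zeta$-diameter, rounded to a power of $2$. On this curve $|Q|\lesssim\rho$, and hence $|P|\lesssim\delta\rho$. In one of $O(d/\rho^2)$ fixed charts, we thus have $|q_0|\lesssim\rho$, $|p_0|\lesssim\delta\rho$, $|p_1|\lesssim\delta$ and $|p_2|\lesssim\delta/\rho$. The total probability is
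\[\lesssim\sum_\rho\frac{d}{\rho^2\delta^2}\cdot\rho^2(\delta\rho)^2\delta^2\min\{1,\delta/\rho\}^2\lesssim d\delta^4=d^{-1.2}.\qedhere\]
\end{proof}

\subsection{The map seen from a critical point}
Let $\PP^\circ$ be the law of
\[F=(P_0+vQ_0,\ Q_0-\bar vP_0)/\sqrt{1+|v|^2}.\]
Here $v$ is uniform on the sphere, and the independent pair $(P_0,Q_0)$ has standard Gaussian coefficients $p_j,q_j$, except that $p_0=p_1=0$. Thus $0$ is a critical point with critical value $v$. Define the probability measure
\[d\PP^*=|p_2q_0|^2\,d\PP^\circ.\]
For every $\Phi\geq0$ invariant under conjugation by rotations and under multiplication of $F$ by a phase,
\begin{equation}\label{KR}
\E\sum_{c\text{ critical}}\Phi(F,c)=(2d-2)\,\E^*\Phi(F,0).
\end{equation}
This is the Kac--Rice formula \cite{AW} for the zeros of $W$. Indeed, the direction of $F(0)$ is uniform, and $\|F(0)\|^2$ has density $xe^{-x}$, which accounts for $|q_0|^2$. By \eqref{wr}, the conditional density of $W(0)$ at zero, multiplied by $|W'(0)|^2$, equals $(2d-2)|p_2|^2/\pi$.

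Given $F(0)$ and $F'(0)$, the law $\PP^\circ$ agrees with the original conditional law. So Lemma \ref{gauss} applies to it, with $0$ listed twice.

\section{Proof step 1: The first iterates of the critical points}\label{step1}

For a critical point $c$, conjugate by a rotation so that $c=0$, and put
\[a=f''(0)/2,\qquad\lambda(c)=af(0),\qquad w=az.\]
The number $\lambda(c)$ doesn't depend on the rotation. Throughout this section we discard the event $\sup\|F\|>L$, which is negligible under all three laws. Write
\[s=|p_2|,\qquad q=|q_0|,\qquad\varrho=\min\{s,q,1\}/L^2.\]
We have $f-v=(1+|v|^2)P_0/(Q_0-\bar vP_0)$. If $|v|\leq1$, Taylor's formula shows that on $|\zeta|\leq\varrho$ the map and its derivative are, in the coordinate $w$,
\begin{equation}\label{local}
\lambda+w^2(1+O(1/L))\qquad\text{and}\qquad2w(1+O(1/L)).
\end{equation}

\subsection{Quadratic critical points}
We call $c$ \emph{quadratic} if $|\lambda(c)|\leq4$, $dL^{-3}\leq|a|\leq dL^3$, and \eqref{local} holds on $|\zeta|\leq L^{-4}$ with relative errors at most $L^{-1/2}$.

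We need the following result of McMullen \cite[Section 4]{McM}. Let $g_\lambda(w)=w^2+\lambda+h(w,\lambda)$ be holomorphic for $|w|,|\lambda|<20$, with $g_\lambda'(0)=0$ and $\sup|h|=\epsilon$ small. Then there is a $(1+O(\epsilon))$-quasiconformal homeomorphism $\phi$ of $\C$ such that, for all $\xi\in\M$, we have $|\phi(\xi)-\xi|=O(\epsilon)$ and $g_{\phi(\xi)}$ is hybrid conjugate to $w^2+\xi$.

\begin{prop}\label{quad}
Let $E\subset\{|\lambda|\leq4\}$ be a Borel set.
\begin{enumerate}
\item[(a)] With probability $1-o(1/d)$, at most one critical point has $|\lambda(c)|\leq4$, and any such point is quadratic.
\item[(b)] The probability that some critical point has $\lambda(c)\in E$ is $(\frac8\pi\area(E)+o(1))/d$.
\item[(c)] With probability at least $(\frac8\pi\area(\M\setminus\Mh)-o(1))/d$, the map is not hyperbolic and has a critical point with $\dist(\lambda(c),\M)=o(1)$.
\end{enumerate}
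\end{prop}
\begin{proof}
Under $\PP^*$ we have $\lambda=v(1+|v|^2)a_0$, where $a_0=\binom d2^{1/2}p_2/q_0$. Given $(P_0,Q_0)$, the density of $\lambda$ is at most $1/(\pi|a_0|^2)$. It is asymptotic to this on bounded sets when $|a_0|\to\infty$. Hence, for any Borel set $E$ and any event $\mathcal E$ concerning $(P_0,Q_0)$,
\begin{equation}\label{lam}
\PP^*[\lambda\in E,\ \mathcal E]\leq\frac{\area(E)}{\pi\binom d2}\,\E^\circ[q^4\mathbf 1_{\mathcal E}],
\end{equation}
with asymptotic equality when $E$ is bounded and $\mathcal E$ is the sure event. As $\E^\circ q^4=2$, formula \eqref{KR} shows that the expected number of critical points with $\lambda(c)\in E$ is $(\frac8\pi\area(E)+o(1))/d$. Taking $\mathcal E=\{\min(s,q)<1/L\}$ shows that the non-quadratic ones contribute $o(1/d)$.

Suppose that $0$ and $c'$ are distinct quadratic critical points. Then $\theta(0,c')\gtrsim1$, and $f$ differs from $f_0=P_0/Q_0$ by a rotation of size $\lesssim1/d$. So the set
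\[\{x:\ \theta(0,x)\gtrsim1,\ \dist(f_0(x),x)\lesssim1/d,\ |f_0'(x)|\lesssim1\},\]
defined with suitable fixed powers of $L$, contains a disc about $c'$ of area $\gtrsim d^{-2}$. By Lemma \ref{gauss}, its expected area under $\PP^\circ$ is $\lesssim d^{-3}$. By Markov's inequality and \eqref{lam}, the expected number of quadratic critical points that are not unique is $o(1/d)$. This proves (a) and (b).

For (c), restrict to $|v|\leq d^{-0.9}$. Given $v$, the law of $((1+|v|^2)P_0,Q_0-\bar vP_0)$ is within $O(|v|\sqrt d)$ of that of $(P_0,Q_0)$ in total variation. Up to an error $O(d^{-2.2})$ under $\PP^*$, we may therefore take $f=v+f_0$ and $\lambda=a_0v$.

Fix $f_0$ with $s,q\geq1/L$. By \eqref{local}, McMullen's result applies to the family obtained by varying $v$, with $\epsilon=O(1/L)$. For $\lambda\in\phi(\M\setminus\Mh)$, the orbit of $0$ doesn't converge to an attracting cycle. The maps $\phi$ tend to the identity, and their Jacobians are locally bounded in $L^p$ for some $p>1$ \cite{Ast}. Hence $\area\phi(\M\setminus\Mh)\to\area(\M\setminus\Mh)$, uniformly in $f_0$. Integrating over $f_0$, and using \eqref{KR} and the uniqueness just proved, we get (c).
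\end{proof}

\subsection{The other critical points}
For a critical point $c$, write $z_j=f^j(c)$ and $D_j=|(f^{j-1})'(z_1)|$.

\begin{defi}
The point $c$ is \emph{$N$-good} if there is $1\leq k\leq\sqrt L$ such that:
\begin{itemize}
\item[(G1)] $|f'(z_j)|\geq1/L$ for $1\leq j<k$, and $D_k\leq d^2$;
\item[(G2)] $\Pi:=\prod_{j=k}^{k+N}\prod_{i=0}^{j-1}\theta(z_i,z_j)\geq d^{-2}$;
\item[(G3)] $\prod_{j=k}^{k+N}\omega(z_j)\geq d^{-16}$.
\end{itemize}
\end{defi}

\begin{prop}\label{goodprop}
Fix $N$ and $\eta>0$. With probability $1-o(1/d)$, every critical point with $\dist(\lambda(c),\M)\geq\eta$ is $N$-good.
\end{prop}
\begin{proof}
By \eqref{KR}, we may take $c=0$ and discard events of $\PP^*$-probability $o(d^{-2})$. We compute under $\PP^\circ$, keeping the weight $s^2q^2\lesssim1$ when it helps.

Let $\mathcal F_j$ be generated by $F(0),F'(0),F(z_1),\dots,F(z_{j-1})$. It determines $z_0,\dots,z_j$. We say that $j$ is a \emph{collision} of \emph{depth} $y$ if $\min_{i<j}\theta(z_i,z_j)=d^{-y}<1$. Put
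\[\sigma_j=\theta(z_0,z_j)^2\prod_{0<i<j}\theta(z_i,z_j).\]
Lemma \ref{gauss} gives
\begin{equation}\label{coll}
\PP^\circ[j+1\text{ is a collision of depth}\geq y,\ \|F(z_j)\|\leq L\mid\mathcal F_j]\lesssim d^{-1-2y}\sigma_j^{-2}.
\end{equation}
Since $z_1=v$ is uniform, the same bound holds unconditionally for $j=0$, with $\sigma_0=1$. We distinguish two cases according to the size of $\zeta_1=\sqrt d\,v$, and first prove (G1) and (G2) in each.

\medskip\noindent\textit{Case 1: $|\zeta_1|\leq\min\{\varrho,d^{-0.01}\}$.}
Let $\Lambda=\max\{1,|\lambda|/10\}$. Summing \eqref{lam} over dyadic ranges of $\Lambda$, we see that $\varrho<\Lambda^{-1.1}L^{-10}$ has probability $O(L^{-16}d^{-2})$. So we assume that $\varrho\geq\Lambda^{-1.1}L^{-10}$.

Let $k\geq2$ be the first index with $|\zeta_k|>\varrho$. Until then, the orbit follows \eqref{local}. If $|\lambda|\geq10$, we have $|w_{j+1}|\geq|w_j|^2/2$ from $j=1$ on. If $|\lambda|<10$ and $\dist(\lambda,\M)\geq\eta$, compactness shows that the orbit stays away from $0$ and reaches $|w|\geq20$ in $O_\eta(1)$ steps, after which the same inequality holds. In both cases,
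\begin{gather*}
k=O_\eta(\log L),\qquad|w_j|\geq c_\eta\Lambda^{2^{j-1}}\quad(1\leq j\leq k),\\
|w_j|\leq|w_k|/2\quad(j<k),\qquad|w_{k-1}|\lesssim\sqrt d.
\end{gather*}
Also $D_k\lesssim|w_{k-1}|^2$, so (G1) holds. Put $\vartheta=\min\{1,|\zeta_k|\}\geq\varrho$. Then $\sigma_k\gtrsim\vartheta^{k+1}$. If none of $k+1,\dots,k+N$ is a collision, then
\[\Pi\gtrsim\vartheta^k\gtrsim\Lambda^{-1.1k}\gtrsim d^{-1.1},\]
because $\Lambda^k\leq\Lambda^{2^{k-1}}\lesssim d$. This is (G2).

Case 1 has probability $\lesssim d^{-1.02}$. By \eqref{coll}, a first collision after time $k$ is thus negligible, unless it occurs at time $k+1$ and $\vartheta<1$. For this last event, fix $k$ and dyadic sizes of $\Lambda,s,q,\vartheta$. There are $d^{o(1)}$ choices. We successively require $|q_0|\lesssim q$, then $|v|\lesssim\Lambda q/(ds)$, then $|P_0(z_1)|\lesssim s|\zeta_1|^2$, and finally the collision. The third requirement has conditional probability $\lesssim s^2$ by Lemma \ref{gauss}. Including the weight, the probability is $\lesssim d^{-2}T$, where
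\[T=\Lambda^2s^2q^6d^{-1}\vartheta^{-2k-2}.\]
Set $Y=\Lambda^{2^k}$. From $\vartheta\geq\varrho$ and $sq\lesssim\varrho$, we get
\[T\lesssim\Lambda^2\varrho^{-2k}/d\lesssim\Lambda^{2+2.2k}/d\leq Y^{1.6}/d.\]
Using instead $\vartheta\gtrsim\Lambda^{2^{k-1}}q/(s\sqrt d)$ for two of the factors $\vartheta^{-1}$, we get
\[T\lesssim\Lambda^{2-2^k}\varrho^{4-2k}\lesssim\Lambda^{2-2^k+2.2(k-2)}\leq Y^{-0.4}.\]
Together these give $T\lesssim d^{-0.2}$, so this event is negligible too.

\medskip\noindent\textit{Case 2: $|\zeta_1|>\min\{\varrho,d^{-0.01}\}$.}
We take $k=1$, so that (G1) is trivial. Let $y_1,y_2,\dots$ be the depths of the successive collisions up to time $N+1$, and let $d^{-e_1},d^{-e_2},\dots$ be the corresponding values of $\sigma$. We fix the times and the dyadic sizes, grouping all depths above $10$ together. We omit terms $o(1)$ in exponents.

The points that are not collisions are $d^{-1/2}$-separated. Hence $e_r\leq(r+1)y_r$, and $e_1=y_1$ unless the first collision is with $z_0$. By \eqref{coll}, the first $r$ collisions have probability $\lesssim d^{-c_r}$, where
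\[c_r=b+\sum_{l\leq r}(1+2y_l)-2\sum_{l<r}e_l.\]
The term $e_l$ can be dropped if collisions $l$ and $l+1$ are not at consecutive times. We can always take $b=0$, and in two situations we can do better.
\begin{itemize}
\item If the first collision is at time $1$ and $y_1>0.01$, then $\varrho<|\zeta_1|$. The weight is $\lesssim d^{-2y_1}$, so we can take $b=2y_1$.
\item Suppose that the first collision is with $z_0$, at a time $i\geq2$, and that $\theta(z_0,z_{i+1})<1$. Then $|P(z_i)|\lesssim d^{-1/2}$, and so $q\dist(v,0)\lesssim|P(0)|\lesssim d^{-1/2}+d^{-y_1}$. This is an $\mathcal F_1$-measurable event, and it allows $b=2\min\{y_1,1/2\}$.
\end{itemize}
Let $\epsilon=10^{-3}$, and discard all patterns with some $c_r>2+\epsilon$. From $c_1$ we get $2y_1\leq1+\epsilon$. If there is a second collision, write $c_2=2+\gamma+2y_2$.

If $\gamma\geq-0.02$, then $y_2\leq0.011$. A third collision would have $c_3\geq3+\gamma-4y_2>2.9$, so there is none.

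If $\gamma<-0.02$, then the first collision is with $z_0$, it has depth above $0.01$, the second follows immediately, and neither situation above occurs. So the second collision is away from $z_0$, and $e_2=y_2$. Since $\gamma\geq-2y_1\geq-1-\epsilon$, we get $y_2\leq1/2+\epsilon$. A third collision has $c_3\geq3+\gamma+2y_3$, so $y_3\leq\epsilon$. A fourth would have $c_4\geq4+\gamma-6y_3>2.9$.

In all remaining patterns, $\Pi\gtrsim d^{-y_1-2y_2-3y_3}\geq d^{-1.6}$. This proves (G2).

\medskip\noindent\textit{The derivatives.}
Fix $k$. Reveal the values $F(z_j)$ for $j\leq k+N$, and then the derivatives $F'(z_j)$ for $k\leq j\leq k+N$. We have $\omega(z_j)=\|F(z_j)\|\,|\alpha_j(F'(z_j))|/\sqrt d$, where the unit form $\alpha_j$ vanishes on $F(z_j)$. By Lemma \ref{gauss}, the conditional standard deviations of these $2N+2$ factors have product $\gtrsim\Pi^2\cdot\Pi^4$. Applying $\E[\sigma/|X|]\leq2$ successively, we find
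\[\E^\circ\Big[\Pi^6\prod_{j=k}^{k+N}\omega(z_j)^{-1}\Big]\lesssim1.\]
So the probability that (G2) holds and (G3) fails is $\lesssim d^{-4}$. Summing over $k$ finishes the proof.
\end{proof}

\section{Proof step 2: The whole critical orbits}\label{step2}

Let $G$ be an independent copy of $F$, and let $f_t$ be the map defined by $F+tG$. For every $t\in\C$, it has the same law as $f$.

\begin{prop}\label{core}
There are absolute constants $N$ and $C_0$, with $C_0$ as large as we wish, such that the following holds for every compact $\mathcal K\subset\Mh$ and all large $d$. Fix a tame $F$ whose critical points are all $N$-good, with at most one exception $c_*$, which is quadratic and has $\lambda(c_*)\in\mathcal K$. Let $t$ be uniform in $\{|t|<d^{-C_0}\}$. With probability $1-O(d^{-2})$ over $(G,t)$:
\begin{enumerate}
\item[(a)] if there is no exception, $f_t$ is Collet--Eckmann;
\item[(b)] otherwise, all critical orbits of $f_t$ converge to one attracting cycle, which has the same period as that of $w^2+\lambda(c_*)$ and the same multiplier up to $o(1)$.
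\end{enumerate}
\end{prop}

We use absolute constants $1\ll C_1\ll C_2\ll A\ll B$, chosen in this order, and set $N=2B+40$ and $r_0=d^{-C_0}=d^{-B-C_2}$. The exponents implicit in $\preceq$ will never depend on $A$ or $B$.

We may assume that $\sup\|G\|\leq L$. For $|t|$ below a fixed negative power of $d$, (T1) and (T2) give the following. All derivatives of $f_t(x)$ in $(t,x)$ of order at most three are $\preceq1$, and $u\preceq|f_t'|\preceq u$. The critical points are simple, and move holomorphically with speed $\preceq1$. On a ball of radius $\succeq1$ about a critical point $c$, the distance from $f_t(x)$ to $f_t(c)$ is comparable to $\dist(x,c)^2$ in the sense of $\preceq$. Finally, by the maximum principle and Rouch\'e's theorem, (T3) holds for $f_t$ and balls of radius $\delta$.

A \emph{pullback} is the component of an iterated preimage along a given orbit. Pullbacks of balls of radius at most $\delta$ are thus simply connected, of diameter at most $d^{-0.56}$.

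The critical points other than $c_*$ will be called \emph{free}. If $c_*$ exists, put $Z=\B(c_*,2\delta)$. There is then a compact \emph{trap} $\T\subset\B(c_*,d^{-0.9})$ such that, for $|t|\leq2r_0$:
\begin{itemize}
\item $\T$ contains $\B(c_*(t),d^{-2})$ and lies in the basin of a cycle as in (b);
\item $f_t$ maps the closed $d^{-2}$-neighbourhood of $\T$ into the interior of $\T$;
\item an orbit segment of length $n$ in $Z\setminus\T$ has derivative at least $\kappa e^{\kappa n}$, where $\kappa=\kappa(\mathcal K)>0$.
\end{itemize}
To see this, take a compact neighbourhood of the closure of the critical orbit of $w^2+\lambda$ that lies in the basin and is mapped into its own interior. Orbits in $\{|w|\leq20\}$ that avoid it expand uniformly, by hyperbolicity. These properties survive the perturbation \eqref{local}, uniformly over $\mathcal K$. In the rest of $Z$, the derivative is at least $2$ and $|w|$ increases. If there is no $c_*$, we put $Z=\T=\emptyset$.

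\subsection{Distortion and initial expansion}
For an orbit $x_1,x_2,\dots$ of $f_t$, write
\[D_j=|(f_t^{j-1})'(x_1)|,\qquad\Sigma_n=\sum_{1\leq j<n}D_j/u(x_j).\]

\begin{lemma}\label{distortion}
Let $y_1,y_2,\dots$ be an orbit of $f_{t'}$, and let $\Delta=\dist(x_1,y_1)+|t-t'|\sum_{j\leq n}D_j^{-1}$. If $\Delta\Sigma_n\leq d^{-C_1}$, then $\dist(x_j,y_j)\preceq\Delta D_j$ for $j\leq n$. Moreover, the derivatives $D_j$ for $j\leq n$, and the distances to the critical set for $j<n$, agree along the two orbits up to a factor $2$.
\end{lemma}
\begin{proof}
Put $\ell_j=\dist(x_j,y_j)$. On the ball of radius $\ell_j$ about $x_j$, we have $|f_{t'}'|=(1+O(\epsilon_j))|f_t'(x_j)|$, with $\epsilon_j\preceq(\ell_j+|t-t'|)/u(x_j)$. Therefore
\[\ell_{j+1}/D_{j+1}\leq(1+O(\epsilon_j))\,\ell_j/D_j+d^C|t-t'|/D_{j+1}.\]
As long as $\sum\epsilon_j$ is small, this gives $\ell_j\preceq\Delta D_j$. In turn, $\sum\epsilon_j\preceq\Delta\Sigma_n$, which closes the induction.
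\end{proof}

Taking $t'=t$, we see that a ball $\B(x_n,\rho)$ with $\rho\leq d^{-C_1-1}D_n/\Sigma_n$ pulls back univalently to $x_1$, with diameter $O(\rho/D_n)$.

For a free critical point $c$, let $z_j=z_j(t)$ be its orbit, and let $n_0=n_0(c)$ be the first time at which $D_j\geq d^B$ for $t=0$. Since $f_t'(c)=0$, the chain rule gives
\begin{equation}\label{tau}
\tau_n:=[(f_t^{n-1})'(z_1)]^{-1}\frac{dz_n}{dt}=\sum_{j=1}^n[(f_t^{j-1})'(z_1)]^{-1}\,\partial_tf_t(z_{j-1}).
\end{equation}

\begin{lemma}\label{initial}
With probability $1-O(d^{-2})$ over $G$, the following holds for all free $c$ and all $|t|\leq2r_0$.
\begin{enumerate}
\item[(a)] $n_0\leq2\sqrt L$ and $D_{n_0}\geq d^B/2$. For $j\leq n_0$, we have $D_j\succeq1$ and $\Sigma_{j+1}\preceq D_j$.
\item[(b)] $|\tau_{n_0}|\succeq1$.
\item[(c)] The pullback of $\B(z_{n_0},\delta)$ to $c$ has diameter less than $d^{-A}$.
\end{enumerate}
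\end{lemma}
\begin{proof}
First let $t=0$. Since $\omega\lesssim1$, every subproduct in (G3) is $\gtrsim d^{-16}$. Together with (G1) and $|f'|\gtrsim\sqrt d\,\omega$, this gives $D_j/D_i\gtrsim d^{-16}$ for $i<j\leq k+N+1$, and $D_{k+N}\geq d^B$. So $k<n_0\leq k+N$, and $u(z_j)\succeq1$ for $j\leq n_0$. This proves (a) at $t=0$. As $D_{n_0}\preceq d^B$, Lemma \ref{distortion} extends it to $|t|\leq d^{-B-C_2/2}$. On this disc, $z_j$ moves by $\preceq d^{-C_2/2}$ for $j\leq n_0$.

At $t=0$, the sum \eqref{tau} is a linear form in $G(z_0),\dots,G(z_{n_0-1})$. The coefficient of $G(z_k)$ has norm $(\|F(z_k)\|D_{k+1})^{-1}\succeq1$. By (G2) and Lemma \ref{gauss}, its standard deviation is $\succeq1$. Thus $|\tau_{n_0}|\succeq1$ outside an event of probability $d^{-4}$. Cauchy's estimates on the larger disc show that $dz_{n_0}/dt$ varies by $\preceq d^{B-C_2/2}$ on $|t|\leq2r_0$. This proves (b).

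For (c), note that $\omega(z_j)\geq d^{-0.01}$ for all but at most $1700$ of the indices $k\leq j\leq n_0$. At such an index, in charts centred at $z_j$ and $z_{j+1}$, we have $|p_1|,|q_0|\gtrsim d^{-0.01}$. So the map is almost linear on $|\zeta|\leq d^{-0.02}$, and it has an inverse branch on $\B(z_{j+1},\delta)$ contracting by $d^{-0.4}$.

The last $A$ indices before $n_0$ all have $D_j\geq d^{B/2}$, so they exceed $k$. They contain a run of $A/2000$ consecutive indices of the above kind. After this run, the pullback has diameter at most $d^{-A/5000}$. By (a) and the remark after Lemma \ref{distortion}, its diameter at $z_1$ is $O(d^{-B/2})$. Hence its diameter at $c$ is $\preceq d^{-B/4}$.
\end{proof}

From now on we fix such a $G$, and take $|t|\leq2r_0$.

\subsection{Expansion away from the critical set}
\begin{lemma}\label{mane}
Let $x_0,\dots,x_n$ be an orbit of $f_t$, with $n\geq1$, such that $x_j\notin\T$ and $u(x_j)>d^{-A}$ for $j<n$. Then
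\[|(f_t^n)'(x_0)|\geq d^{-4A}e^{n/d}.\]
If $x_n$ is within $d^{-A}$ of a free critical point, then also $u(x_0)\,|(f_t^n)'(x_0)|\succeq1$.
\end{lemma}
\begin{proof}
Assume first that $x_n\notin Z$, as is the case in the second assertion. Let $U_j\ni x_j$ be the pullbacks of $\B(x_n,\delta)$. None contains $c_*$, whose orbit stays in $\T$. If $U_j$ contains a free point $c$, then $n-j\leq n_0(c)$, since otherwise Lemma \ref{initial}(c) would give $u(x_j)<d^{-A}$. So $f_t^n$ has degree at most $10^{2\sqrt L}=d^{o(1)}$ on $U_0$.

Now pull back a smaller ball $\B(x_n,\rho)$. Suppose that its pullback at time $j<n$ contains a critical point $c$. Then $z_l(c)\in\B(x_n,\rho)$, where $l=n-j\leq n_0(c)$.

In the second assertion this is impossible for a suitable $\rho\succeq1$, because $u(z_l(c))\succeq1$ and $u(x_n)\leq d^{-A}$. The ball thus pulls back univalently, and Koebe's theorem gives that assertion.

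In general, Lemma \ref{initial}(a) and the remark after Lemma \ref{distortion} show that the pullback has diameter $\preceq\rho$ at time $j+1$, and so $\preceq\sqrt\rho$ at time $j$. For $\rho=d^{-2.1A}$, this contradicts $u(x_j)>d^{-A}$. By the Schwarz lemma,
\[|(f_t^n)'(x_0)|\gtrsim d^{-2.1A}/\diam U_0.\]

Let $r$ be the number of times $m\leq n$ with $x_m\notin Z$. The pullbacks to $x_0$ of the corresponding balls $\B(x_m,\delta)$ are nested. By (T3) and the bound on the degrees, two consecutive ones are separated by an annulus of modulus at least $d^{-o(1)}$. Gr\"otzsch's inequality gives $\diam U_0=O(\exp(-rd^{-o(1)}))$.

For an arbitrary segment, apply this up to the last time outside $Z$. Bound the next step using $|f_t'|\succeq u$, and use the expansion in $Z\setminus\T$ afterwards. The derivative is then at least $d^{-3.5A}\exp(rd^{-o(1)})$. A block of length $\lceil\sqrt d\rceil$ either has $r\geq d^{1/5}$, or contains a stay of length $d^{1/5}$ in $Z$. In both cases its derivative is at least $2$. Cutting the orbit into such blocks and a remainder proves the lemma.
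\end{proof}

\subsection{Returns}
Put $\Xi_n=B\log d+n/d$. We say that $t$ satisfies $(H_n)$ if
\[D_j\geq e^{\Xi_j/2}\qquad\text{and}\qquad\Sigma_j\leq D_j^{1.01}\]
for every free $c$ and every $n_0(c)<j\leq n$ such that $z_1,\dots,z_{j-1}\notin\T$.

A time $m>n_0$ is \emph{essential} for $c$ if $z_1,\dots,z_m\notin\T$, $u(z_m)\leq d^{-A}$ and $\Sigma_m/D_m\leq u(z_m)^{-1/2}$. In this section, the \emph{depth} of a time $m$ is $-\log u(z_m)$. Let $X_n$ be the set of $|t|<r_0$ that satisfy $(H_{n-1})$ and for which, for some free $c$, the essential times before $n$ have total depth greater than $\frac12 10^{-4}\,\Xi_n$.

\begin{lemma}\label{induction}
If $|t|<r_0$ and $t\notin\bigcup_nX_n$, then $t$ satisfies $(H_n)$ for all $n$.
\end{lemma}
\begin{proof}
Assume $(H_{n-1})$, and fix a free $c$ with $n_0<n$. Suppose first that $z_1,\dots,z_{n-1}$ are at distance more than $d^{-2}$ from $\T$.

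\medskip\noindent\textit{Bound periods.}
Let $m<n$ satisfy $u(z_m)=e^{-\nu}\leq d^{-A}$. The nearest critical point $c'$ is free, and we mark its quantities with a prime. Let $p$ be the largest $l\leq n-m$ with $e^{-2\nu}\Sigma'_l\leq d^{-C_2}$. By Lemma \ref{distortion}, $z_{m+l}$ stays within $d^{-10}$ of $z'_l$ for $l\leq p$. In particular $z'_l\notin\T$ for $l\leq\min\{p,n-m-1\}$. So $(H_{n-1})$ and Lemma \ref{initial} apply to $c'$ up to time $\min\{p+1,n-m\}$. We obtain
\begin{equation}\label{bound}
D_{m+p}\succeq e^{-\nu}D'_pD_m\succeq e^{-\nu}D_m,\qquad\Sigma_{m+p}-\Sigma_m\preceq e^\nu D_m,\qquad p\leq6d\nu.
\end{equation}
The last bound follows from $e^{(p-1)/2d}\preceq D'_{p-1}\leq e^{2\nu}$. If $m+p<n$, the maximality of $p$ gives $e^{2\nu}\preceq\Sigma'_{p+1}\preceq(D'_{p+1})^{1.01}\preceq(D'_p)^{1.01}$, and so
\begin{equation}\label{gain}
D_{m+p}\succeq e^{0.98\nu}D_m.
\end{equation}

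Define the \emph{returns} $m_1<m_2<\dots<n$ as follows: $m_1$ is the first positive time with $u\leq d^{-A}$, and $m_{i+1}$ is the first such time from $m_i+p_i$ on. Let $\nu_i$ be their depths, and $S_j=\sum_{m_i<j}\nu_i$. A time is \emph{unbound} if it lies in no interval $(m_i,m_i+p_i)$.

Apply Lemma \ref{mane} between bound periods, and \eqref{bound} during them. Since $d^{-4A}\geq e^{-4\nu_i}$, we get, for unbound $j<n$,
\begin{equation}\label{growth}
D_n/D_j\geq d^{-4A}\exp\big((n-j)/d-12(S_n-S_j)\big).
\end{equation}
Grouping each bound period with its return, we deduce that
\begin{equation}\label{sum}
\Sigma_n/D_n\leq d^{5A}\sum_{j<n\text{ unbound}}\exp\big(13(S_n-S_j)-(n-j)/d\big).
\end{equation}

\medskip\noindent\textit{Most of the depth is essential.}
For $m_i+p_i\leq j<m_{i+1}$, the two parts of Lemma \ref{mane} bound $D_j/(u(z_j)D_{m_{i+1}})$ by $d^{5A}e^{-(m_{i+1}-j)/d}$ and by $d^C$. The sum of these terms is therefore $\preceq1$. The second part also gives $D_{m_{i+1}}\succeq D_{m_i+p_i}$.

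Write $\beta_i=\log^+(\Sigma_{m_i}/D_{m_i})$. The same argument before $m_1$ gives $\beta_1\leq0.01\nu_1$. With \eqref{bound} and \eqref{gain}, we find
\[\beta_{i+1}\leq\max\{0.03\nu_i,\ \beta_i-0.8\nu_i\}.\]
After the last return, define $\beta_{i+1}$ to be the right-hand side. Thus $\beta$ increases by at most $0.03\nu_i$ at each return. At a non-essential return we have $\beta_i>\nu_i/2$, and $\beta$ decreases by at least $0.47\nu_i$. As $\beta\geq0$, the non-essential returns have total depth at most $S_n/10$. Since $t\notin X_n$, it follows that
\begin{equation}\label{S}
S_n\leq10^{-4}\,\Xi_n.
\end{equation}
Now \eqref{growth} with $j=n_0$, and \eqref{sum}, give $D_n\geq e^{0.9\Xi_n}$ and $\Sigma_n\leq e^{0.002\Xi_n}D_n$. This is stronger than required.

It remains to treat an orbit that has avoided $\T$ before time $n$, but has come within $d^{-2}$ of it. This can only happen at time $n-1$, and then $u(z_{n-1})\geq d^{-2}$. The stronger bounds hold at time $n-1$, and the last step costs a factor $\preceq1$. So $(H_n)$ holds in this case too.
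\end{proof}

\subsection{The excluded parameters}
Suppose that $t$ satisfies $(H_m)$, where $m>n_0$ and $z_1,\dots,z_{m-1}\notin\T$. Then $\sum_{j\leq m}D_j^{-1}\preceq1$. By \eqref{tau}, $|\tau_m-\tau_{n_0}|\preceq d^{-B/2}$, so $|\tau_m|\succeq1$. Put
\[R_m(t)=d^{-C_2}/(4\Sigma_m)\leq r_0.\]
We apply Lemma \ref{distortion} on the disc of radius $d^{C_2/2}R_m(t)$ about $t$, followed by Cauchy's estimates. On the disc of radius $R_m(t)$, we find that $D_m$ is constant up to a factor $2$, and that $z_m$ is injective with bounded distortion. Moreover,
\begin{equation}\label{param}
\dist(z_m(t'),z_m(t''))\succeq D_m(t)\,|t'-t''|.
\end{equation}

\begin{lemma}\label{exclusion}
$\area(\bigcup_nX_n)\leq d^{-2}\pi r_0^2$.
\end{lemma}
\begin{proof}
Fix $c$, times $m_1<\dots<m_r<n$, and integers $\nu_1,\dots,\nu_r\geq A\log d-1$. Let $E$ be the set of $|t|<r_0$ satisfying $(H_{n-1})$ for which each $m_i$ is essential, with depth in $[\nu_i,\nu_i+1)$. Put $m_{r+1}=m_r+1$. Let $O_i$ be the union, over $t\in E$, of the discs of radius $R_{m_i}(t)$ about $t$. We claim that
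\[\area(O_{i+1})\leq e^{-0.9\nu_i}\area(O_i).\]

By Vitali's lemma, $E$ is covered by discs from the $i$-th family whose concentric fifths are disjoint. Consider one of them, with centre $t$ and radius $R$. The critical points move much more slowly than $z_{m_i}$. So by \eqref{param}, the part of $E$ in this disc is covered by $2d$ sets of diameter
\[\preceq e^{-\nu_i}/D_{m_i}(t)\preceq e^{-\nu_i/2}R,\]
where we used that $m_i$ is essential at $t$. At each point $t'$ of this part, we also have $R_{m_{i+1}}(t')\leq e^{-\nu_i}/D_{m_i}(t')\preceq e^{-\nu_i/2}R$. Its contribution to $O_{i+1}$ thus has area $\preceq e^{-\nu_i}R^2$. This proves the claim, because $A$ is large.

Hence $\area(E)\leq4\pi r_0^2\exp(-0.9\sum\nu_i)$. To cover $X_n$, we only need choices with $\sum\nu_i\geq4\cdot10^{-5}\,\Xi_n$. Summing over these and over $c$,
\[\frac{\area(X_n)}{\pi r_0^2}\leq8d\,e^{-1.6\cdot10^{-5}\Xi_n}\Big(1+\sum_{\nu\geq A\log d-1}e^{-\nu/2}\Big)^n\leq8d\,e^{-10^{-5}\Xi_n}.\]
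The sum over $n$ is $O(d^{2-10^{-5}B})$, which is enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Part (a) follows from Lemmas \ref{initial}, \ref{induction} and \ref{exclusion}. For (b), fix a free $c$. Let $X$ be the set of $|t|<r_0$ outside $\bigcup X_n$ for which its orbit never enters $\T$. It suffices to show that $X$ has zero area.

Let $t\in X$. By \eqref{S}, $n/2d-13S_n\to\infty$. So there are infinitely many unbound times $n$ at which this quantity exceeds its values at all earlier unbound times. For these, \eqref{sum} gives $\Sigma_n/D_n\leq3d^{5A+1}$. Hence $R_n(t)\to0$, while $z_n$ maps the disc of radius $R_n(t)$, with bounded distortion, over a ball about $z_n(t)$ of radius independent of $n$.

The points $z_n(t)$ lie in the Julia set, since $D_n\to\infty$. Pass to a convergent subsequence. Arbitrarily close to the limit, there is a disc that some iterate maps into the interior of $\T$, for all parameters near $t$. So a fixed proportion of each of the discs above lies outside $X$. Thus $X$ has no density point, and its area is zero.
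\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Let $t$ be uniform in $\{|t|<r_0\}$, and recall that $f_t$ has the same law as $f$. For $0<\eta<1$, let $\M_\eta$ be the $\eta$-neighbourhood of $\M$.

By Lemma \ref{tame} and Propositions \ref{quad} and \ref{goodprop}, the following holds with probability at least $1-(\frac8\pi\area(\M_\eta)+o(1))/d$: the pair $F$ is tame, and all critical points are $N$-good with $\lambda(c)\notin\M_\eta$. Bounded values of $\lambda(c)$ change by $\preceq r_0=o(1)$ in passing between $f$ and $f_t$. So Proposition \ref{core}(a) gives
\[\PP\big[f\text{ is Collet--Eckmann, and }\lambda(c)\notin\M_{\eta/2}\text{ for all }c\big]\geq1-\frac{\frac8\pi\area(\M_\eta)+o(1)}d.\]
Letting $\eta\to0$ proves (iii).

This event is disjoint from the one in Proposition \ref{quad}(c), and neither contains a hyperbolic map. Therefore
\[\limsup\ d\cdot\PP[f\text{ is hyperbolic}]\leq\frac8\pi\big(\area(\M_\eta)-\area(\M\setminus\Mh)\big).\]
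As $\eta\to0$, the right-hand side tends to $\frac8\pi\area(\Mh)$.

Conversely, let $O\subset\mathbb N\times\C$ be open. Let $\Mh(O)$ be the set of $\lambda\in\Mh$ whose attracting cycle has its period and multiplier in $O$, and let $\mathcal K\subset\Mh(O)$ be compact. By the same three results, the hypothesis of Proposition \ref{core}(b) holds with probability $(\frac8\pi\area(\mathcal K)+o(1))/d$. Let $\mathcal E(O)$ be the event that $f$ is hyperbolic with a single attracting cycle, whose period and multiplier lie in $O$. Exhausting $\Mh(O)$ by compact sets, we obtain
\[\liminf\ d\cdot\PP[\mathcal E(O)]\geq\frac8\pi\area(\Mh(O)).\]
For $O=\mathbb N\times\C$, this matches the upper bound. That proves (i), and the uniqueness in (ii). The convergence in distribution follows from the case of general $O$, by the portmanteau theorem.
\end{proof}

\end{document}
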